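\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rh}{\mathrm{h}}
\newcommand{\eps}{\varepsilon}
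\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sev}{Sev}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Kummer type manifolds and nodal divisors]{Hyperk\"ahler manifolds of Kummer type and nodal divisors on abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The intermediate Jacobian of a projective hyperk\"ahler manifold of Kummer type is known to be an abelian fourfold of Weil type. We go in the opposite direction, and find the hyperk\"ahler manifold as a variety of nodal divisors on such a fourfold. This gives a projective model for a locally complete family of Kummer type in every dimension $2n\ge 4$.
\end{abstract}

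\maketitle

\section{Introduction}

The generalized Kummer variety $K_n(J)$ of an abelian surface $J$ is a hyperk\"ahler manifold of dimension $2n$ \cite{beauville}, and its deformations are said to be of Kummer type. For $n\ge2$, a polarized manifold of Kummer type has $4$ moduli and a polarized abelian surface has only $3$, so the general one does not come from a surface. It is a well-known problem to describe it by projective geometry, as the lines on a cubic fourfold describe a locally complete family of $\mathrm{K3}^{[2]}$ type \cite{BD}. In dimension $4$ this was recently achieved by Giovenzana, Rojas and Song \cite{GRS}, whose fourfolds are components of intersections of Heisenberg-invariant cubics in $\bP^8$. In dimension $6$, Floccari and Fu \cite{FF} approach the problem through a finite quotient birational to a manifold of $\mathrm{K3}^{[3]}$ type. There is also a categorical approach, using noncommutative abelian surfaces \cite{BPPZ}. As far as we know, no projective model has been available in higher dimensions. This paper gives one for every $n\ge2$.

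To state the result, put $N=n+1$. Let $(B,L)$ be a general member of the $4$-dimensional family, written down in \S\ref{ss:weil}, of abelian fourfolds with multiplication by $\sqrt{-N}$ and a polarization of type $(1,1,N,N)$. In $|L|=\bP^{N^2-1}$, consider the divisors whose singularities are exactly $2N(N+2)$ nodes. There are more nodes than parameters, so a dimension count predicts no such divisors. We show in Theorem~\ref{thm:main} that they exist, and that:
\begin{itemize}
\item they form a variety with an irreducible component whose closure $X\subset|L|$ is a smooth hyperk\"ahler manifold of Kummer type and dimension $2n$;
\item $\cO_X(1)$ has square $2$ and divisibility $1$, and $B$ is isogenous to the intermediate Jacobian of $X$;
\item a general polarized manifold of Kummer type with these invariants arises in this way.
\end{itemize}
The component in question is the one obtained by deformation from a singular Kummer variety as $B$ moves away from a product. We do not decide whether there are others.

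The link between Kummer type and Weil type is due to O'Grady \cite{ogrady} and Markman \cite{markman}. From Markman's later work \cite{secant} we borrow the idea of applying Orlov's equivalence to an external product of two sheaves on $J$, and then deforming the result as a twisted sheaf using the semiregularity map. The sheaves that we need are not semiregular. What saves the argument is that their moduli space is compact, so the obstructions form a global section of a vector bundle with very few sections. The other main ingredient is a calculation with the heat equation, which shows that the supports of the deformed sheaves are nodal.

The paper is laid out as follows. In \S\ref{sec:prelim}, we collect what is needed about abelian varieties. In \S\ref{sec:sheaves}, we construct the sheaves and deform them, which produces a family of hyperk\"ahler manifolds mapping to $|L|$. In \S\ref{sec:nodes}, we find the singularities of the corresponding divisors, and in \S\ref{sec:main} we prove the theorem. A check on the number of nodes and the first examples are in \S\ref{sec:complements}.

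\subsection{Notation}

We work over $\bC$. Throughout, $n\ge2$, $N=n+1$, and $\delta=2N(N+2)$. A node is an ordinary double point, and $\Sev(L)\subset|L|$ is the locally closed set of divisors whose singularities are exactly $\delta$ nodes.

A \emph{square presentation} of a sheaf is a local description of it as the cokernel of a square matrix with nonzero determinant. The determinants cut out the \emph{Fitting divisor}. Square presentations lift to flat deformations.

A manifold $X$ of Kummer type and dimension $2n$ is simply connected and has $b_3=8$. A line bundle $h$ on it has $\chi(h)=N\binom{q(h)/2+n}{n}$, where $q$ is the Beauville--Bogomolov form; see \cite{debarre,ogrady}. Let $\cK_n$ be the moduli space of pairs $(X,h)$ with $h$ ample of square $2$ and divisibility $1$. It is irreducible of dimension $4$ \cite{onorati}.

\section{Preliminaries on abelian varieties}\label{sec:prelim}

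\subsection{A family of Weil type}\label{ss:weil}

Let $\fD$ be the set of pairs $\tau=(T,t)$, where $T$ is a symmetric $2\times2$ matrix, $t\in\bC$, $\im T>0$, and $\det\im T>N(\im t)^2$. With $\eps=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, define three $4\times4$ matrices in $2\times2$ blocks:
\[
\Omega=\begin{pmatrix}T&t\eps\\-Nt\eps&T\end{pmatrix},\qquad
\Pi=\begin{pmatrix}N&0\\0&1\end{pmatrix},\qquad
\psi=\begin{pmatrix}0&1\\-N&0\end{pmatrix}.
\]
Then $\Pi\Omega$ is symmetric with positive definite imaginary part. Set $B_\tau=\bC^4/(\bZ^4+\Omega\bZ^4)$, with coordinates $z=(x,y)\in\bC^2\times\bC^2$. The series
\[
\vartheta_k(z)=\sum_{\nu\in(k/N,0)+\bZ^4}\exp\bigl(\pi i\,\nu^{\top}\Pi\Omega\nu+2\pi i\,\nu^{\top}\Pi z\bigr),\qquad k\in(\bZ/N)^2,
\]
are a basis for the sections of a line bundle $L_\tau$ of type $(1,1,N,N)$. They satisfy
\begin{equation}\label{eq:heat}
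2\pi i\,\partial_t\vartheta_k=\nabla\vartheta_k,\qquad \nabla=\partial_{x_1}\partial_{y_2}-\partial_{x_2}\partial_{y_1}.
\end{equation}

The matrix $\psi$ commutes with $\Omega$, and satisfies $\psi^2=-N$ and $\psi^\top\Pi\psi=N\Pi$. Each of its eigenvalues has multiplicity $2$. So $B_\tau$ is of Weil type, and $\fD$ is the full period domain for this structure. In particular, a very general $B_\tau$ is simple \cite[\S6]{vG}. The pairs $(B_\tau,L_\tau)$ descend to an algebraic family, with constant $2$-torsion, over a smooth arithmetic quotient of $\fD$. The word ``general'' refers to the Zariski topology of this quotient.

Fix a point $o=(T_0,0)$ such that $J=\bC^2/(\bZ^2+T_0\bZ^2)$ is the Jacobian of a smooth genus $2$ curve. Let $\theta$ be the Riemann theta function of $J$, let $\Theta$ be its divisor, and put $\Theta_a=\Theta+a$. Then $B_o=J\times J$, and the sections of $L_o$ are the products $f(x)\theta(y)$ with $f\in\rH^0(J;N\Theta)$. Let $\cP$ be the Poincar\'e bundle on $J\times J$. Write $p=c_1(\cP)$ and $\omega=[\Theta]$, and let $\omega_1,\omega_2$ be the two pullbacks of $\omega$. Thus $\ell=c_1(L_o)=N\omega_1+\omega_2$.

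\begin{lemma}\label{lem:hodge}
The class $\gamma=\omega_2e^{p/2}+N\omega_1e^{-p/2}$ remains a sum of Hodge classes on every $B_\tau$. Explicitly,
\[
\gamma=\ell+\eta-\frac{\ell^3}{24N},\qquad \eta=\frac{(\omega_2-N\omega_1)p}{2}.
\]
\end{lemma}

\begin{proof}
For $\lambda\in\bC$, the map $\lambda\,\mathrm{pr}_1^*+\mathrm{pr}_2^*\colon\rH^1(J;\bC)\to\rH^1(B_o;\bC)$ sends $\omega$ to $\omega(\lambda)=\lambda^2\omega_1+\lambda p+\omega_2$. So $\omega(\lambda)^3=0$, which gives $\omega_1p^2=-\omega_1^2\omega_2$ and $\omega_2p^2=-\omega_1\omega_2^2$. Also $\omega_ip^3=0$ for reasons of degree. The formula follows.

For $\lambda=\pm\sqrt{-N}$, the image of the above map is an eigenspace of $\psi^*$, and $\omega(\lambda)^2$ spans its top exterior power. This line has type $(2,2)$ on every $B_\tau$, and $\eta$ is a multiple of $\omega(\sqrt{-N})^2-\omega(-\sqrt{-N})^2$.
\end{proof}

\subsection{Sums of theta divisors}

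Let $\Sigma\subset\Sym^NJ$ be the variety of cycles with sum $0$, and let $\rho\colon K=K_n(J)\to\Sigma$ be the Hilbert--Chow resolution. Define
\[
g\colon\Sigma\to|N\Theta|=|L_o|,\qquad (a_1,\dots,a_N)\mapsto\Theta_{a_1}+\dots+\Theta_{a_N}.
\]
This model of $\Sigma$ is studied in \cite{ABGR}. We include a proof of the scheme-theoretic statement that we use.

\begin{lemma}\label{lem:sigma}
The map $g$ is a closed embedding whose image lies in no hyperplane. The line bundle $\rho^*g^*\cO(1)$ has square $2$ and divisibility $1$.
\end{lemma}

\begin{proof}
The curves $\Theta_a$ are irreducible and distinct, so $g$ is injective. Near a cycle $\sum m_j[b_j]$ with distinct $b_j$, the space $\Sym^NJ$ is a product of germs $(\Sym^{m_j}\bC^2,0)$. It is enough to show that generators of the maximal ideal of each factor are, on $\Sigma$, pulled back by $g$.

Consider a factor with $m_j=m$, and translate so that $b_j=0$. Choose $x_0\in\Theta$ on no other $\Theta_{b_j}$, and a line through $x_0$ transverse to $\Theta$. For small $a$, the curve $\Theta_a$ meets this line at a point with coordinate $r(a)=l(a)+O(|a|^2)$, where $l$ is a nonzero multiple of $d\theta(x_0)$. The sums $\sum_{i=1}^m r(a_i)^k$ are symmetric functions of the intersection of the divisor with the line near $x_0$. Hence they are pulled back from holomorphic functions on $|N\Theta|$.

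The Gauss map of $\Theta$ is not constant, so as $x_0$ varies the powers $l^k$ span all forms of degree $k$. By Weyl's theorem on multisymmetric functions \cite[Chapter II]{weyl}, the leading terms $\sum_i l(a_i)^k$ generate the graded coordinate ring of $\Sym^m\bC^2$. So our functions generate the maximal ideal.

The image is invariant under $J[N]$, whose projective action on $\rH^0(N\Theta)$ is irreducible, so it lies in no hyperplane. Finally, $g^*\cO(1)$ is induced by $\cO(\Theta)^{\boxtimes N}$. Its class is therefore $\omega$, in the unimodular summand $\rH^2(J;\bZ)$ of $\rH^2(K;\bZ)$.
\end{proof}

\subsection{Semiregularity review}

Let $\cF$ be a coherent sheaf on an abelian variety $B$, with Atiyah class $\at$. The semiregularity map is
\[
\sigma\colon\Ext^*(\cF,\cF)\to\bigoplus_{a,b}\rH^b(B;\Omega^a)=\rH^*(B;\bC),\qquad e\mapsto\tr\bigl(e\circ\exp(-\at)\bigr),
\]
so that $\sigma(\mathrm{id})=\ch(\cF)$. We use the following result of Buchweitz--Flenner \cite[\S5]{BF}; see also \cite{pridham}.

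\begin{theorem}\label{thm:BF}
Let $\cB\to S$ be a smooth projective family over a smooth germ $(S,o)$ with maximal ideal $\fm$, and let $S_k$ be defined by $\fm^{k+1}$. Let $\cF$ be a coherent sheaf on $B_o$ whose Chern character remains a sum of Hodge classes over $S$. Given a flat deformation of $\cF$ over $S_k$, the obstruction in $\Ext^2(\cF,\cF)\otimes\fm^{k+1}/\fm^{k+2}$ to extending it over $S_{k+1}$ is killed by $\sigma$.
\end{theorem}

The space $\fg(B)=\rH^0(T_B)\oplus\rH^1(\cO_B)$ acts on $\rH^*(B;\bC)$ by contraction and wedge product. Define $\kappa\colon\fg(B)\to\Ext^1(\cF,\cF)$ by $\kappa(\xi)=\xi\lrcorner\at$ on the first summand and $\kappa(\xi)=\xi\cdot\mathrm{id}$ on the second. If each of $\xi,\xi'$ lies in one of the summands, then
\begin{equation}\label{eq:clifford}
\sigma\bigl(\kappa(\xi)\kappa(\xi')\bigr)=\pm\,\xi\xi'\ch(\cF).
\end{equation}
Indeed, $\sigma$ is linear over $\rH^*(\cO_B)$. Contraction is a derivation which commutes with the trace, and $\at$ commutes up to sign with $\Ext^*(\cF,\cF)$ by naturality. So $\sigma(\kappa(\xi)e)=\pm\xi\sigma(e)$ for homogeneous $e$; compare \cite[\S4]{BF}.

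\section{A construction of sheaves}\label{sec:sheaves}

\subsection{Sheaves on $J\times J$}

Give $J^3$ the coordinates $(c,x,y)$, and put $r(c,x,y)=(c+x,c)$ and $\pi(c,x,y)=(x,y)$. The functor
\[
\Phi\colon\mathrm{D}^b(J\times J)\to\mathrm{D}^b(B_o),\qquad \Phi(G)=\rR\pi_*(r^*G\otimes\cP_{c,y})[1]
\]
is an automorphism of $J\times J$ followed by a Fourier transform in one variable and a shift. So it is an equivalence \cite{mukai,orlov}. Write $\cP_y=\cP|_{J\times\{y\}}$. Choose a line bundle $W$ of degree $1$ on the curve $\Theta$ so that $W\otimes\cP_y$ has a nonzero section exactly when $y\in\Theta$. For a subscheme $Z\subset J$ of length $N$, with cycle $(a_1,\dots,a_N)$, set $\cF_Z=\Phi(I_Z\boxtimes W)$.

\begin{lemma}\label{lem:FZ}
$\cF_Z$ is a sheaf with square presentations, and its Fitting divisor is $J\times\Theta+\sum_i\Theta_{a_i}\times J$. Moreover $\ch(\cF_Z)e^{p/2}=\gamma$.
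\end{lemma}

\begin{proof}
The object $\cG_0=\Phi(\cO_J\boxtimes W)$ is the first direct image of the family $W\otimes\cP_y$. It is locally the cokernel of multiplication by $\theta(y)$, and $\ch(\cG_0)=\omega_2$. The object $\cG_i=\Phi(\cO_{a_i}\boxtimes W)[-1]$ is the line bundle on $\Theta_{a_i}\times J$ obtained from $W\otimes\cP$ by substituting $c=a_i-x$. So $\ch(\cG_i)=\omega_1e^{-p}$. The ideal sequence of $Z$ shows that $\cF_Z$ is an extension of $\cG_0$ by an iterated extension of $\cG_1,\dots,\cG_N$. All of the claims follow.
\end{proof}

Let $M_1=J^{[N]}\times\Pic^0(J)$ be the moduli space of the sheaves $E=I_Z\otimes\alpha$. Let $M_2\cong J\times\Pic^0(J)$ be the moduli space of degree $1$ line bundles $W'$ on translates of $\Theta$. Their tangent spaces are $\Ext^1(E,E)$ and $\Ext^1(W',W')$. By the same proof, the objects $\Phi(E\boxtimes W')$ form a flat family of sheaves over $M=M_1\times M_2$. We identify $K$ with the submanifold of $M$ where $Z$ has sum $0$, $\alpha$ is trivial, and $W'=W$. Its normal bundle is trivial.

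\subsection{Deforming the whole family}

The class that stays Hodge is $\gamma$ rather than $\ch(\cF_Z)$, so we have to twist. The bundle $\cP^2$ is invariant under translation by $B_o[2]$, so its theta group contains a finite Heisenberg group
\[
1\to\mu_4\to H\to B_o[2]\to1.
\]
Let $H$ act on every $B_\tau$ through translation by $2$-torsion points. An \emph{$H$-sheaf} is an $H$-equivariant coherent sheaf on which $\mu_4$ acts by scalar multiplication. On $B_o$, the functor $\cF\mapsto\cF'=[2]^*\cF\otimes\cP^2$ is an equivalence from coherent sheaves to $H$-sheaves, and $\ch(\cF_Z')=[2]^*\gamma$.

In general, an $H$-sheaf is a twisted sheaf on $B_\tau/B_\tau[2]=B_\tau$. Local sections of $[2]$ turn it into an ordinary sheaf on small open sets of this quotient, and we speak of its square presentations and its Fitting divisor in that sense. The Ext groups of $H$-sheaves are the $H$-invariants in the ordinary ones. The obstruction to deforming an $H$-sheaf is the obstruction for its underlying sheaf.

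Let $S\subset\fD$ be a small ball around $o$, which we shrink freely, and let $\cB\to S$ be the family of \S\ref{ss:weil}. Simple $H$-sheaves on the fibers have a relative moduli space $\cM\to S$; see \cite{AK,KO}, and \cite{lieblich} for twisted sheaves. It is a locally Hausdorff complex space which locally carries a universal family.

\begin{lemma}\label{lem:18}
\begin{enumerate}[\rm(a)]
\item The family $\Phi(E\boxtimes W')'$ embeds $M$ as an open subspace of the fiber $\cM_o$, and $M$ has a Hausdorff neighborhood in $\cM$.
\item The groups $\Ext^2$ of these $H$-sheaves form a vector bundle $\Ob$ on $M$. If $s\in\rH^0(M;\Ob)$ and $\sigma(s(m))=0$ for one point $m$, then $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Phi$ is an equivalence, we compute Ext groups on $J\times J$ by the K\"unneth formula. The sheaves are simple, distinct ones have no nonzero maps between them, and $\Ext^1=\Ext^1(E,E)\oplus\Ext^1(W',W')$. So $M\to\cM_o$ is injective and is an isomorphism on tangent spaces. As $M$ is smooth, it is an open embedding.

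By semicontinuity of $\Hom$, distinct points of $M$ have disjoint neighborhoods in $\cM$. The pairs of distinct points of $\cM$ which cannot be separated form a closed set, because the diagonal is locally closed. This set misses the compact set $M\times M$, so it misses $U\times U$ for some open $U\supset M$. This proves (a).

The K\"unneth formula and Serre duality also give
\[
\Ob\cong\cO\oplus(T_{M_1}\boxtimes T_{M_2})\oplus\cO.
\]
The manifold $M_1$ has the \'etale cover $K\times J\times\Pic^0(J)$, and $K$ has no vector fields. Hence $\rh^0(\Ob)\le1+4\cdot4+1=18$.

The classes $\kappa(\xi)\kappa(\xi')$ are $H$-invariant and define global sections of $\Ob$. By \eqref{eq:clifford}, it suffices to show that the classes $\xi\xi'[2]^*\gamma$ span a space of dimension at least $18$. Pullback by an isogeny, multiplication by $e^{p/2}$, and the Fourier transform all carry the space of operators $\fg$ to itself; the last one exchanges contraction and wedge product. So we may replace $[2]^*\gamma$ by $v\otimes\omega$, where $v=\ch(I_Z)=1-N[\mathrm{pt}]$, and let $\fg(J)\oplus\fg(J)$ act on it.

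The maps $\xi\mapsto\xi v$ and $\xi\mapsto\xi\omega$ are injective on $\fg(J)$, and $\bigwedge^2\fg(J)$ kills neither $v$ nor $\omega$. So the three spaces
\[
\Bigl(\bigwedge\nolimits^2\fg(J)\,v\Bigr)\otimes\omega,\qquad \fg(J)v\otimes\fg(J)\omega,\qquad v\otimes\Bigl(\bigwedge\nolimits^2\fg(J)\,\omega\Bigr)
\]
have dimensions at least $1,16,1$. They are independent, since in the first factor they involve the groups $\rH^b(\Omega^a)$ with $b-a=2,1,0$ respectively.
\end{proof}

\begin{proposition}\label{prop:smooth}
The map $\cM\to S$ is smooth along $M$.
\end{proposition}

\begin{proof}
Let $\cM_k$ be the open subspace of $\cM\times_SS_k$ supported on $M$. We show by induction that $\cM_k$ is smooth over $S_k$. The case $k=0$ is Lemma~\ref{lem:18}(a).

Cover $\cM_k$ by small Stein open sets $U_k$ with universal families $\cE$, and lift each to a space $U_{k+1}$ smooth over $S_{k+1}$. The obstruction to extending $\cE$ over $U_{k+1}$ is a section of $\Ob\otimes\fm^{k+1}/\fm^{k+2}$ over $U_k\cap M$. Let $j\colon S_k\to U_k$ be any section through a point $m$. Since $j$ lifts to $S_{k+1}$, the value of the obstruction at $m$ is the obstruction to extending $j^*\cE$ over $S_{k+1}$.

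This description does not involve the choice of $U_{k+1}$, so the local obstructions glue to a global section over $M$. Its values are killed by $\sigma$, by Lemma~\ref{lem:hodge} and Theorem~\ref{thm:BF}. So it vanishes by Lemma~\ref{lem:18}(b).

We therefore get maps $U_{k+1}\to\cM_{k+1}$ which are open embeddings on the closed fiber. Their sources are flat over $S_{k+1}$, so they are open embeddings. This completes the induction.
\end{proof}

\begin{proposition}\label{prop:family}
There is a smooth proper family $\cX\to S$ of hyperk\"ahler manifolds with $X_o=K$, which locally carries a flat family of $H$-sheaves extending the $\cF_Z'$. Their Fitting divisors define a holomorphic family of maps $\phi_\tau\colon X_\tau\to|L_\tau|$, with $\phi_o=g\circ\rho$.
\end{proposition}

\begin{proof}
The normal bundle of $K$ in $M$ is trivial, so its $\rH^1$ vanishes. By Kodaira's stability theorem \cite{kodaira}, $K$ extends to a smooth proper family $\cX\subset\cM$ over $S$. Small deformations of $K$ are hyperk\"ahler.

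After shrinking $S$, all of the corresponding sheaves have square presentations, and their Fitting divisors form a relative divisor. Its class in $\Pic(B_\tau)$ is constant on $X_\tau$, as $X_\tau$ is simply connected. This class equals $L_o$ at $\tau=o$. Since $L_\tau$ is ample, we can translate by a section of $\cB$ vanishing at $o$ so that it equals $L_\tau$ for all $\tau$. Lemma~\ref{lem:FZ} identifies $\phi_o$.
\end{proof}

\section{Counting nodes}\label{sec:nodes}

We use the following local model several times.

\begin{lemma}\label{lem:local}
Let $U,V,z_1,z_2,t$ be coordinates near the origin of $\bC^5$, and let $\alpha,\beta$ be holomorphic functions. Let $\alpha_0,\beta_0$ be their restrictions to the surface $U=V=t=0$. For $k\ge1$ and small $t\ne0$, consider the hypersurface $UV=t^k\alpha\beta$ near the origin of $\bC^4$.
\begin{enumerate}[\rm(a)]
\item If the divisor of $\alpha_0\beta_0$ is smooth or empty, then the hypersurface is smooth.
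\item If $\alpha_0,\beta_0$ are coordinates centered at the origin, then the hypersurface has exactly one singular point. It is the node $U=V=\alpha=\beta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a singular point, $U$ and $V$ are $O(t^k)$. Hence $\alpha\beta=O(t^k)$, and also $\partial_{z_i}(\alpha\beta)=0$. A limit of such points as $t\to0$ is a singular point of the divisor of $\alpha_0\beta_0$, which proves (a). In (b), use $U,V,\alpha,\beta$ as coordinates.
\end{proof}

Choose $Z=\{a_1,\dots,a_N\}\in K$, and write $\Theta_i=\Theta_{a_i}$. We require that:
\begin{enumerate}[\rm(i)]
\item the $\Theta_i$ meet pairwise transversally, and no three of them meet;
\item for $i\ne j$, no point of $\Theta_i\cap\Theta_j$ is a Weierstrass point of $\Theta_i$;
\item for $i\ne j$ and $a=a_i-a_j$, the curves $\Theta_a$ and $\Theta_{-a}$ meet transversally and away from $\Theta$.
\end{enumerate}
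These conditions are invariant under translation, so it is enough to check them for general $(a_i)\in J^N$. Only the end of (iii) needs comment. If $y$ and $y\pm a$ lie on $\Theta$ with $a\ne0$, then the divisors $2[y]$ and $[y+a]+[y-a]$ on this curve are linearly equivalent. So $y$ is a Weierstrass point, and $a$ is confined to a curve.

Take a section of $\cX$ through $Z$ over the line $\{(T_0,t)\}$. Let $\cF_t$ be the corresponding $H$-sheaves, and let $D_t$ be their Fitting divisors.

\begin{proposition}\label{prop:nodes}
For small $t\ne0$, the singularities of $D_t$ are exactly $\delta$ nodes, and $\cF_t$ needs two generators at each of them.
\end{proposition}

\begin{proof}
Rescale $t$ by $2\pi i$. By \eqref{eq:heat}, $D_t$ has an equation
\[
s=\exp(t\nabla)\bigl((f_0+tf_1+t^2f_2+\cdots)(x)\,\theta(y)\bigr)=s_0+ts_1+t^2s_2+\cdots,
\]
where $f_k\in\rH^0(N\Theta)$ and $f_0=\prod_i\theta(x-a_i)$. In particular,
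\[
s_1=\nabla(f_0\theta)+f_1\theta,\qquad s_2=\tfrac12\nabla^2(f_0\theta)+\nabla(f_1\theta)+f_2\theta.
\]
The divisor $D_0$ has normal crossings, with components $J\times\Theta$ and $\Theta_i\times J$. Its double surfaces are the $N$ surfaces $\Theta_i\times\Theta$ and the $N(N-1)$ surfaces $\{b\}\times J$ with $b\in\Theta_i\cap\Theta_j$. Its triple curves are the $\{b\}\times\Theta$. By compactness, it suffices to work near each singular point of $D_0$. We put $u=\theta(x-a_i)$, $v=\theta(x-a_j)$, and $w=\theta(y)$.

\smallskip
\emph{Step 1: points of $\Theta_i\times\Theta$ off the triple curves.}
On this surface, $s_1$ is a unit times $d\theta(x-a_i)\wedge d\theta(y)$. The Gauss map of $\Theta$ is its hyperelliptic map. So the divisor of $s_1$ on $\Theta_i\times\Theta\cong\Theta\times\Theta$ is the sum of the diagonal and the graph of the hyperelliptic involution. These two curves cross transversally at the six Weierstrass points, which avoid the triple curves by (ii).

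Locally, $\cF_Z$ is the cone of the evaluation map from the complex $\cO\xrightarrow{w}\cO$, which computes the cohomology of $W\otimes\cP_y$, to $\cG_i=\cO/(u)$. So it has a presentation $\left(\begin{smallmatrix}u&e\\0&w\end{smallmatrix}\right)$. On our surface, $e$ is the value at $a_i-x$ of the section of the degree $1$ line bundle $W\otimes\cP_y$. Thus $e$ cuts out a smooth irreducible curve, with multiplicity one.

By flatness, $\cF_t$ has a presentation $\left(\begin{smallmatrix}U&\alpha\\t\beta&V\end{smallmatrix}\right)$, where $U,V,\alpha$ reduce to $u,w,e$ at $t=0$. Its determinant $UV-t\alpha\beta$ is a unit times $s$. On the surface $u=w=0$ we have $UV=O(t^2)$, so $\alpha_0\beta_0$ is a unit times $s_1$ there. Hence $\alpha_0$ cuts out one of our two curves and $\beta_0$ cuts out the other. By Lemma~\ref{lem:local}, we get six nodes and no other singular points. The presentation matrix vanishes at each node.

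\smallskip
\emph{Step 2: points of $Y=\{b\}\times(J\setminus\Theta)$, where $b\in\Theta_i\cap\Theta_j$.}
Near $Y$ we have $\cF_Z=\cG_i\oplus\cG_j$. So $\cF_t$ has local presentations $\left(\begin{smallmatrix}U&t\alpha\\t\beta&V\end{smallmatrix}\right)$, where $U,V$ reduce to $u,v$, and $s$ is a unit times $UV-t^2\alpha\beta$. It follows that $s_1$ vanishes on $Y$. Since $df_0(b)=0$, this means that
\begin{equation}\label{eq:f1}
f_1(b)=0.
\end{equation}

The restrictions $\alpha_0,\beta_0$ are the off-diagonal components of the first-order deformation of $\cG_i\oplus\cG_j$. Changing the local trivialization of $\cB$ or of the twist affects only the diagonal components, and a change of basis which is trivial modulo $t$ adds multiples of $u$ and $v$. So $\alpha_0,\beta_0$ are global sections of the two sheaves $\mathcal{E}xt^1(\cG_j,\cG_i)$ and $\mathcal{E}xt^1(\cG_i,\cG_j)$ on $Y$. The normal bundle of $Y$ is trivial, so these sheaves are the restrictions of $\cP_a$ and $\cP_{-a}$, where $a=a_i-a_j$.

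For fixed $y$, the critical value of $s$ as a function of $x$ near $b$ is a unit times $t^2\alpha_0\beta_0+O(t^3)$. We compute it in a second way. Center $x$ at $b$. After scaling $s$ and making the same $\mathrm{SL}_2$ change of coordinates in $x$ and $y$, which preserves $\nabla$, we have $f_0=x_1x_2+O(|x|^3)$. Write $f_1=k_1x_1+k_2x_2+O(|x|^2)$ and $f_2(b)=k_3$. Then
\begin{align*}
s_1&=x_1(k_1\theta-\partial_1\theta)+x_2(k_2\theta+\partial_2\theta)+O(|x|^2),\\
s_2&=-\partial_1\partial_2\theta+k_1\partial_2\theta-k_2\partial_1\theta+k_3\theta+O(|x|),
\end{align*}
where $\theta=\theta(y)$. Completing the square shows that the critical value is $t^2G/\theta+O(t^3)$, with
\[
G=\partial_1\theta\,\partial_2\theta-\theta\,\partial_1\partial_2\theta+(k_3-k_1k_2)\theta^2\in\rH^0(J;2\Theta).
\]

The section $G$ does not vanish identically on $\Theta$. So its divisor is the sum of the closures of the divisors of $\alpha_0$ and $\beta_0$. These closures are effective divisors in the classes $\cP_a(m\Theta)$ and $\cP_{-a}((2-m)\Theta)$, for some integer $m$. As $\cP_a$ is nontrivial, $m=1$. Hence they are $\Theta_a$ and $\Theta_{-a}$, in some order. (The resulting factorization of $G$ is a case of Fay's identity.) By (iii) and Lemma~\ref{lem:local}, we get two nodes and no other singular points. Again the presentation matrix vanishes at each node.

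\smallskip
\emph{Step 3: points of the triple curves.}
Complete $u,v,w$ to coordinates $u,v,w,z$ near a point $P$ of $\{b\}\times\Theta$. By \eqref{eq:f1}, $s_1$ lies in the ideal $(u,v)$. After dividing by a unit, we can write
\[
s=uvw+t(Av+Bu)+t^2C
\]
with $A,B,C$ holomorphic. On the triple curve, $A$ and $B$ are the derivatives of $\theta(y)$ in the directions tangent to $\Theta_i$ and $\Theta_j$ at $b$. They have no common zero by (i), and their zeros are simple by (ii). By symmetry, assume that $A(P)\ne0$.

Suppose that a sequence of singular points of $D_t$, with $t\ne0$ and $t\to0$, converges to $P$. The equation $\partial_vs=0$ gives $uw=-t(A(P)+o(1))$. So $u\ne0$ and $t=o(u)$. The equation $w\,\partial_ws=0$ gives $uvw=o(|t|\max(|u|,|v|))$. Comparing these, we get $v=o(u)$. Now divide the equations $s=0$ and $\partial_zs=0$ by $tu$ and pass to the limit. This gives $B(P)=\partial_zB(P)=0$, a contradiction. So there are no singular points near the triple curves.

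\smallskip
The total number of nodes is $6N+2N(N-1)=\delta$.
\end{proof}

\begin{lemma}\label{lem:conditions}
For small $t\ne0$, the space of sections of $L_{(T_0,t)}$ vanishing at the nodes of $D_t$ has dimension at most $2n+1$.
\end{lemma}

\begin{proof}
Let $\Gamma=\bigcup_{i<j}\Theta_i\cap\Theta_j$. By Step 2, for each $b\in\Gamma$ some node tends to a point $(b,y)$ with $\theta(y)\ne0$. A section $f(x)\theta(y)$ of $L_o$ vanishes there if and only if $f(b)=0$. By semicontinuity, the dimension is at most $\rh^0(J;I_\Gamma(N\Theta))$. Condition (i) gives an exact sequence
\[
0\to\cO_J^{N-1}\to\bigoplus_{i=1}^N\cO_J(\Theta_i)\to I_\Gamma(N\Theta)\to0,
\]
in which the $i$th summand is multiplied by $\prod_{j\ne i}\theta(x-a_j)$. Hence $\rh^0(I_\Gamma(N\Theta))\le N-(N-1)+2(N-1)=2n+1$.
\end{proof}

\section{Assembling the pieces}\label{sec:main}

Put $h_\tau=\phi_\tau^*\cO(1)$. By Lemma~\ref{lem:sigma}, it has square $2$ and divisibility $1$. It is nef and big, so $X_\tau$ is projective.

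\begin{proposition}\label{prop:complete}
The local systems $\rH^3(X_\tau;\bQ)^*$ and $\rH^1(B_\tau;\bQ)$ are isomorphic as variations of Hodge structure over $S$, up to a Tate twist. The classifying map from $S$ to the deformation space of $(K,h_o)$ is open.
\end{proposition}

\begin{proof}
Let $\cE$ be a local universal family over $\cX$. For large $k$, the direct image $\cV$ of $\cE\otimes L^k$ on $\cX$ is locally free and nonzero. The sheaves $\cE\otimes\cV^*$ glue to a sheaf on $\cX\times_S\cB$. Let $\zeta_\tau\in\rH^3(X_\tau;\bQ)\otimes\rH^1(B_\tau;\bQ)$ be the K\"unneth component of its $\ch_2$. This is a flat family of Hodge classes.

We claim that $\zeta_o\ne0$. Since $\rH^1(K)=0$, the factors $\cV^*$ and $\cP^2$ and the pullback $[2]^*$ only multiply this component by a nonzero number. So we may use the family $\cF_Z$ instead. Let $\cZ\subset K\times J$ be the universal subscheme. By Grothendieck--Riemann--Roch, the part of our class involving $\rH^1$ of the second factor of $B_o$ is
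\[
\pm\int_{c\in J}[\cZ]_{3,1}\cdot\omega\cdot c_1(\cP_{c,y}),
\]
where $[\cZ]_{3,1}$ is the component in $\rH^3(K)\otimes\rH^1(J)$. By hard Lefschetz, this is nonzero as soon as $[\cZ]_{3,1}$ is.

As a map $\rH^3(J)\to\rH^3(K)$, the class $[\cZ]_{3,1}$ sends $\alpha$ to $\rho^*(\sum_i\mathrm{pr}_i^*\alpha)$. The map $\rho^*$ is injective, because $\Sigma$ has quotient singularities. The pullback of $\sum_i\mathrm{pr}_i^*\alpha$ along $a\mapsto(a,a,-2a,0,\dots,0)$ is $-6\alpha$. This proves the claim, and it is here that we use $N\ge3$.

A very general $B_\tau$ is simple, so $\zeta_\tau\colon\rH^3(X_\tau)^*\to\rH^1(B_\tau)$ is surjective. Both sides have dimension $8$, so it is an isomorphism. Consequently, $\tau$ is constant along any curve over which $X_\tau$ is constant. So the classifying map has discrete fibers. Its source and target are smooth of dimension $4$, so it is open.
\end{proof}

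\begin{lemma}\label{lem:embedding}
For $\tau$ in a dense open subset of $S$, the map $\phi_\tau$ is a closed embedding, given by the complete linear system $|h_\tau|$.
\end{lemma}

\begin{proof}
Identify $|L_\tau|$ with $\bP=\bP^{N^2-1}$ using the $\vartheta_k$, and let $Q$ be the cone of $\cO_{\bP\times S}\to\rR\phi_*\cO_\cX$. Its derived restriction to $\bP\times\{\tau\}$ is the cone of $\cO_\bP\to\rR\phi_{\tau*}\cO_{X_\tau}$. We have $\rR\rho_*\cO_K=\cO_\Sigma$. So by Lemma~\ref{lem:sigma}, the restriction at $\tau=o$ has cohomology only in negative degrees. By Nakayama's lemma, the same holds for $Q$ after shrinking $S$, and hence for all of its restrictions. Thus $\cO_\bP\to\phi_{\tau*}\cO_{X_\tau}$ is surjective, and $\phi_\tau$ is a closed embedding whenever it is finite.

By Proposition~\ref{prop:complete}, a very general $X_\tau$ has Picard number $1$. So $h_\tau$ is ample, and $\phi_\tau$ is finite, on a dense open subset of $S$. By Lemma~\ref{lem:sigma}, the image lies in no hyperplane for $\tau$ near $o$. Finally, $\rh^0(h_\tau)=\chi(h_\tau)=N^2$.
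\end{proof}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $N=n+1$. For general $\tau\in\fD$, the variety of divisors in $|L_\tau|=\bP^{N^2-1}$ whose singularities are exactly $2N(N+2)$ nodes has an irreducible component whose closure $X$ satisfies the following.
\begin{enumerate}[\rm(a)]
\item $X$ is a smooth hyperk\"ahler manifold of Kummer type and dimension $2n$.
\item $\cO_X(1)$ has square $2$ and divisibility $1$, and $X$ is embedded by its complete linear system.
\item The intermediate Jacobian of $\rH^3(X)$ is isogenous to $B_\tau$.
\end{enumerate}
Conversely, a general point of $\cK_n$ is a pair $(X,\cO_X(1))$ obtained in this way.
\end{theorem}

\begin{proof}
Call a point of $\cX$ good if its divisor lies in $\Sev(L_\tau)$, its sheaf needs two generators at each node, and the sections of $L_\tau$ vanishing at the nodes form a space of dimension at most $2n+1$. At a node of such a divisor, the sheaf has a $2\times2$ presentation whose four entries are local coordinates. This persists under deformation, so the good points form an open set. It is nonempty by Proposition~\ref{prop:nodes} and Lemma~\ref{lem:conditions}. Together with Lemma~\ref{lem:embedding}, this gives a nonempty open set $S^\circ\subset S$ over which $X_\tau$ is embedded in $|L_\tau|$ and has good points.

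Let $\tau\in S^\circ$, and let $D\in X_\tau$ be good. Near $D$, the locus $\Sev(L_\tau)$ is defined by the vanishing of the $\delta$ critical values of a section near the nodes of $D$. The differentials of these functions are the evaluations at the nodes. So $\Sev(L_\tau)$ has dimension at most $2n$ at $D$. It contains a neighborhood of $D$ in $X_\tau$, so $X_\tau$ is the closure of one of its components. This proves (a)--(c) for $\tau\in S^\circ$, using Proposition~\ref{prop:complete} for (c).

It remains to spread this out. Pass to a finite \'etale cover of a dense Zariski open subset of the arithmetic quotient of $\fD$. We may then assume that the closures of the components of $\Sev(L_\tau)$ form finitely many flat families, and that each family either is smooth or has no smooth fiber. One of them agrees with $\cX$ over a nonempty open subset of $S^\circ$, so it is smooth. Its general fiber satisfies (a) and (b), and it satisfies (c) by analytic continuation of $\zeta_\tau$. By Proposition~\ref{prop:complete}, the image of its classifying map contains an open subset of the irreducible variety $\cK_n$. So that map is dominant.
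\end{proof}

\section{Complements}\label{sec:complements}

\subsection{The number of nodes}

The nodes found in \S\ref{sec:nodes} are the points where a square presentation has corank $2$, so Porteous' formula gives an independent check on their number. It predicts $c_2^2-c_1c_3$ points, where the $c_i$ are the Chern classes associated with the character $\gamma$. The relations in Lemma~\ref{lem:hodge} give $\ell^4=24N^2$, $\ell\eta=0$, and $\eta^2=2N$. Hence
\[
c_1=\ell,\qquad c_2=\frac{\ell^2}{2}-\eta,\qquad c_3=\frac{\ell^3}{6}-\frac{\ell^3}{12N},
\]
and $c_2^2-c_1c_3=2N^2+4N=\delta$. For a general divisor in $X$, the proof of Theorem~\ref{thm:main} shows that these nodes impose only $N^2-(2n+1)=n^2$ conditions on $|L_\tau|$.

\subsection{Low dimensions}

Theorem~\ref{thm:main} shows in particular that the polarization of a general point of $\cK_n$ is very ample. By Riemann--Roch, the degree of $X$ is $N(2n)!/n!$. The first cases are as follows.
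\[
\begin{array}{c|c|c|c|c}
\dim X&\text{type of }L&\text{nodes}&|L|&\deg X\\\hline
4&(1,1,3,3)&30&\bP^8&36\\
6&(1,1,4,4)&48&\bP^{15}&480\\
8&(1,1,5,5)&70&\bP^{24}&8400
\end{array}
\]

\end{document}
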